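\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,mathrsfs}
\usepackage[margin=1in]{geometry}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\newtheorem{introthm}{Theorem}
\renewcommand{\theintrothm}{\Alph{introthm}}
\numberwithin{equation}{section}

\newcommand{\CC}{\mathbb C}
\newcommand{\ZZ}{\mathbb Z}
\newcommand{\NN}{\mathbb N}
\newcommand{\VV}{\mathbb V}
\newcommand{\cC}{\mathscr C}
\newcommand{\cS}{\mathscr S}
\newcommand{\cB}{\mathcal B}
\newcommand{\bF}{\mathbf F}
\newcommand{\gl}{\mathfrak{gl}}
\newcommand{\fsl}{\mathfrak{sl}}
\newcommand{\so}{\mathfrak{so}}
\DeclareMathOperator{\sh}{sh}
\DeclareMathOperator{\End}{End}
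\DeclareMathOperator{\Res}{Res}
\DeclareMathOperator{\res}{res}

\title[Hidden supersymmetry in type B]{Hidden supersymmetry, Langlands branching and the extension problem in type B}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We construct an isomorphism between a category of finite-dimensional modules of the quantum affine algebra of type $B_n^{(1)}$ and a category of modules of the super Yangian of $\fsl(2n|1)$. It leaves the underlying vector spaces unchanged, and it turns Langlands branching into restriction to the Yangian of $\fsl_{2n}$. This gives the algebraic explanation asked for by Guo, Li and Wang (arXiv:2507.06570). As a consequence, we determine all finite-dimensional $U_q(\so_{2n+1})$-modules, irreducible or not, that extend to the quantum affine algebra.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

\subsection{Background}
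Let $\mathfrak g$ be a simple Lie algebra. It is an old problem to decide which finite-dimensional $U_q(\mathfrak g)$-modules extend to the quantum affine algebra $U_q(\hat{\mathfrak g})$. In type $A$ all of them do, by means of the evaluation homomorphism. In the other types there is no such homomorphism, and Drinfeld \cite{D} found, for Yangians, that already the adjoint representation must be enlarged by a trivial summand. The theory of minimal affinizations \cite{CP} studies the smallest enlargements of an irreducible module. To our knowledge, the problem for arbitrary modules has not been solved for any $\mathfrak g$ outside type $A$.

In this paper $\mathfrak g=\so_{2n+1}$ with $n\ge2$. We write the character $\chi(V)$ of a module as a Laurent polynomial in $x_1^{1/2},\dots,x_n^{1/2}$. The spin module has character
\[
\Sigma=\prod_{i=1}^n\big(x_i^{1/2}+x_i^{-1/2}\big).
\]
For a module $M$ over $\fsl_{2n}$, let $\varpi(M)$ be its character evaluated at
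\[
(x_1,\dots,x_n,x_n^{-1},\dots,x_1^{-1}).
\]
If $\lambda\in\ZZ^{2n}$ is dominant, that is, weakly decreasing, let $s_\lambda$ be the value of $\varpi$ on the irreducible $\gl_{2n}$-module of highest weight $\lambda$. Put $s_\lambda=0$ for all other $\lambda\in\ZZ^{2n}$.

\subsection{Langlands branching}
The Langlands dual of type $B_n^{(1)}$ is the twisted type $A_{2n-1}^{(2)}$. Frenkel and Hernandez \cite{FH} compared characters of the two quantum affine algebras by a map $\Pi$. In our coordinates, $\Pi$ keeps the monomials with integer exponents and reads them as weights of $\mathfrak{sp}_{2n}$. For a simple module $V$ with integer weights, they conjectured that $\Pi(\chi(V))$ dominates the character of a simple module of the dual algebra with the same highest weight, and even that it is the character of a module of the dual algebra. They proved the first statement for Kirillov--Reshetikhin modules. The finite type analogue of the second is a theorem of Littelmann and of McGerty, see \cite{McG}.

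Guo, Li and Wang \cite{GLW} proved both statements for the snake modules that they call shortened, and found an explicit branching rule. It has the form of a restriction rule for general linear Lie algebras. Their proof is an identity of characters, and they leave open the problem of explaining it algebraically.

Several earlier observations point to the Lie superalgebra $\gl(2n|1)$. Brito and Mukhin \cite{BM} noticed that the $q$-characters of certain snake modules are sums over supertableaux of type $(2n|1)$. Tsuboi \cite{Ts1,Ts2} obtained solutions of the type $B$ $T$-system and Kirillov--Reshetikhin characters as reductions of those of $\gl(2n|1)$, and related spin modules to asymptotic typical modules. He was guided by the correspondence of Zhang, and of Xu and Zhang \cite{XZ}, between type $B_n^{(1)}$ and the \emph{twisted} quantum affine superalgebra of $\gl(2n|1)$. We show that $\fsl(2n|1)$ and its Yangian act on type $B$ modules themselves.

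\subsection{Main results}
Let $\cC$ be the Hernandez--Leclerc category of type $B_n^{(1)}$. Every simple finite-dimensional module is a tensor product of spectral shifts of simple objects of $\cC$. The Grothendieck ring $K(\cC)$ is graded: the spin modules have degree $1$ or $-1$, according to their spectral parameter, and the other fundamental modules have degree $0$. Let $\cC^\kappa$ be the subcategory of degree $\kappa$. The monoidal category $\cC^0$ contains every simple object whose highest monomial lies in the lattice considered in \cite{FH}, and in particular the snake modules of \cite{GLW}.

Let $Y$ be the super Yangian of $\fsl(2n|1)$, with Cartan currents $\psi_1,\dots,\psi_{2n}$ for the Dynkin diagram whose two middle nodes are odd. Let $\cS$ be the category of finite-dimensional $Y$-modules on which the eigenvalues of $\psi_j(u)$ have all their zeros and poles in $n-j+2\ZZ$.

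\begin{introthm}[= Theorem~\ref{thm:A}]
There is an isomorphism of categories $\bF:\cC^0\to\cS$ which changes neither the underlying vector spaces nor the morphisms. It identifies $q$-characters and induces an isomorphism of Grothendieck rings. Moreover $\chi(V)=\varpi(\bF V)$.
\end{introthm}

The algebra $Y$ contains the Yangian $Y_0$ of $\fsl_{2n}$. On $\cC^0$, Langlands branching is restriction to this subalgebra. The next theorem extends it to all of $\cC$, keeping track of spectral parameters.

\begin{introthm}[= Theorem~\ref{thm:B}]
There is a ring homomorphism $\cB$ from $K(\cC)$ to the Grothendieck ring of finite-dimensional $Y_0$-modules, given explicitly on fundamental modules, which sends the class of every module to the class of a module. For $V\in\cC^0$ it is the class of the restriction of $\bF V$. For $V\in\cC^\kappa$ we have $\varpi(\cB[V])=\Sigma^{\kappa}\chi(V)$.
\end{introthm}

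The two conjectures above follow for all simple modules of type $B_n^{(1)}$ (Corollary~\ref{cor:FH}). They give only a necessary condition on characters, and the superalgebra gives the exact one. For dominant $\lambda\in\ZZ^{2n}$ and $1\le k\le 2n$, put
\begin{equation}\label{eq:T}
T_{\lambda,k}=\sum_{\theta\in\{0,1\}^{2n},\ \theta_k=0}s_{\lambda-\theta}.
\end{equation}

\begin{introthm}[= Theorem~\ref{thm:C}]
A finite-dimensional $U_q(\so_{2n+1})$-module of type $1$ extends to the quantum affine algebra if and only if its character is a sum of polynomials of the forms $T_{\lambda,k}$ and $\Sigma s_\lambda$.
\end{introthm}

Our proof has three parts.
\begin{enumerate}
\item On a finite-dimensional module, the relations among raising operators alone, or lowering operators alone, follow from the other Drinfeld relations (Lemma~\ref{lem:auto}). This adapts the classical argument that integrability implies the Serre relations; compare \cite{GTL}.
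\item We split each current of type $B_n^{(1)}$ in two, according to the parity of its poles. The structure functions of the resulting $2n$ currents have the same zeros and poles as those of $Y$ (Lemma~\ref{lem:quiver}). Multiplying the currents by suitable Cartan series then converts one action into the other. This way of modifying currents goes back to Gautam and Toledano Laredo \cite{GTL}. The matching is analogous to the folding of \cite{H10}, treated with shuffle algebras in \cite{NW}.
\item We identify the evaluation modules of $Y$ inside $\cC^0$, and reach the other degrees by tensoring with spin modules at distant spectral parameters.
\end{enumerate}

We do not claim that $\bF$ is monoidal, and the last step from $Y_0$ to the twisted algebra is made in Grothendieck rings. The homomorphism $\cB$ differs from the isomorphism of Kashiwara, Kim and Oh \cite{KKO}, which sends simple modules to simple modules and does not preserve dimensions.

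\subsection{Organization}
Section~\ref{sec:prelim} collects the known facts that we use. Section~\ref{sec:local} describes the modules of both algebras by local data at the poles of their currents. In Section~\ref{sec:functor} we construct $\bF$ and study evaluation modules. Section~\ref{sec:branching} proves the branching theorem, and Section~\ref{sec:extension} solves the extension problem.

\section{Preliminaries}\label{sec:prelim}
Section~\ref{ss:pres} presents the two algebras in a common notation. Sections~\ref{ss:U} and~\ref{ss:Y} recall their finite-dimensional representations, and Section~\ref{ss:gl} recalls those of $\gl(2n|1)$. We fix $q\in\CC^*$, not a root of unity, and a logarithm of $q$.

\subsection{Drinfeld presentations}\label{ss:pres}
Let $U$ be the quantum loop algebra of $\so_{2n+1}$, with $q_i=q^2$ for $i<n$ and $q_n=q$. The letter $A$ stands for $U$ or $Y$. Each comes with a set of nodes, a symmetric matrix $b$, a function $\sh$, and an affine curve with ring of functions $\mathcal O$. The entries of $b$ not determined by the table are zero.
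\[
\begin{array}{c|c|c}
 & U & Y\\ \hline
\text{nodes} & 1,\dots,n & 1,\dots,2n\\
\text{odd nodes} & \text{none} & n,\ n+1\\
b_{ii} & 2\ (i<n),\quad 1\ (i=n) & 2\ (i\ne n,n+1),\quad 0\ (i=n,n+1)\\
b_{i,i+1} & -1 & -1\ (i\ne n),\quad 1\ (i=n)\\
\sh(u) & q^u-q^{-u} & u\\
\mathcal O & \CC[q^{2u},q^{-2u}] & \CC[u]
\end{array}
\]
The curve has two points at infinity for $U$ and one for $Y$. Put $\sigma_{ij}=-1$ if $i$ and $j$ are both odd nodes, and $\sigma_{ij}=1$ otherwise. Put
\[
g_{ij}(u,w)=\frac{\sh(u-w+b_{ij})}{\sh(u-w-b_{ij})}.
\]
The algebra $A$ is generated by elements $e_i[\varphi]$ and $f_i[\varphi]$, linear in $\varphi\in\mathcal O$, and by the coefficients of a power series $\psi_i(u)$ at each point at infinity. The relations are as follows.
\begin{itemize}
\item[(R1)] The coefficients of the $\psi_i$ commute. For $Y$ the constant term of $\psi_i$ is $1$. For $U$ the constant terms at $q^{2u}=\infty$ and $q^{2u}=0$ are mutually inverse elements $K_i$ and $K_i^{-1}$.
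\item[(R2)] At each point at infinity,
\[
\psi_i(u)e_j[\varphi]=e_j[g_{ij}(u,\cdot)\varphi]\,\psi_i(u),\qquad
\psi_i(u)f_j[\varphi]=f_j[g_{ij}(u,\cdot)^{-1}\varphi]\,\psi_i(u).
\]
\item[(R3)] $e_i[\varphi]f_j[\varphi']-\sigma_{ij}f_j[\varphi']e_i[\varphi]=\delta_{ij}\oint\varphi\varphi'\psi_i\,du$, where $\oint$ is minus the sum of the formal residues at infinity.
\item[(R4)] Quadratic and Serre relations among the $e_i[\varphi]$ alone, and among the $f_i[\varphi]$ alone.
\end{itemize}
These are the usual presentations \cite{H05,Tsy}, with the $f_i$ rescaled and with Yangian parameter $2$. We will not need the form of (R4). We do need the triangular decomposition $A\cong A^-\otimes A^0\otimes A^+$, where $A^0$ is the commutative algebra presented by (R1), and $A^+$, $A^-$ are generated by the $e$'s and the $f$'s respectively \cite{H05,Tsy}.

An \emph{$\ell$-weight} of a finite-dimensional module is a joint generalized eigenvalue of $(\psi_i)_i$. The \emph{$q$-character} is the formal sum of the $\ell$-weights with their multiplicities. A simple module is determined by its highest $\ell$-weight.

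\subsection{Modules of type $B_n^{(1)}$}\label{ss:U}
All $U$-modules are of type $1$. For $a\in\ZZ$, let $y_{i,a}$ be the $\ell$-weight whose $i$-th component is $\sh(u-a+b_{ii})/\sh(u-a)$ and whose other components are $1$. In the notation of \cite{FR} it is $Y_{i,q^{2a-b_{ii}}}$. Let $\cC$ be the category of finite-dimensional modules whose $\ell$-weights are Laurent monomials in the $y_{i,a}$. Its simple objects are the modules $L(m)$, where $m$ is a dominant monomial, that is, one with nonnegative exponents. Write $V_{i,a}=L(y_{i,a})$ and $S_a=V_{n,a}$. Then $\chi(S_a)=\Sigma$. We use the following standard facts.
\begin{itemize}
\item[(U1)] The $q$-character is an injective ring homomorphism on $K(\cC)$, and $K(\cC)$ is the polynomial ring in the $[V_{i,a}]$ \cite{FR}.
\item[(U2)] Every $\ell$-weight of $L(m)$ is $m$ times a product of inverses of tuples $(g_{ij}(u,a))_i$ with $a\in\ZZ$ \cite{FM}.
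\item[(U3)] Every simple finite-dimensional $U$-module is a tensor product of spectral shifts of simple objects of $\cC$ \cite{HL}.
\item[(U4)] For fixed $m$, the module $L(m)\otimes S_a$ is simple for all but finitely many $a$ \cite{Ch}.
\end{itemize}
Set $\deg y_{n,a}=(-1)^a$ and $\deg y_{i,a}=0$ for $i<n$. The tuples in (U2) have degree $0$. Let $\cC^\kappa$ consist of the modules all of whose $\ell$-weights have degree $\kappa$. Then $K(\cC)=\bigoplus_\kappa K(\cC^\kappa)$ is a graded ring.

\subsection{The super Yangian}\label{ss:Y}
Order the basis of $\CC^{2n|1}$ so that the odd vector is the $(n+1)$-st. Put $\epsilon_{n+1}=-1$, $\epsilon_a=1$ for $a\ne n+1$, and $\rho_j=\epsilon_1+\dots+\epsilon_j$. Let $Y(\gl(2n|1))$ be the RTT Yangian, with generators $t_{ab}(u)$, coproduct $t_{ab}\mapsto\sum_ct_{ac}\otimes t_{cb}$, and diagonal Gauss factors $D_a(u)$.

By \cite{Pe,Tsy}, $Y$ is the subalgebra fixed by all rescalings of the matrix $(t_{ab}(u))$ by scalar series, and $Y(\gl(2n|1))$ is the tensor product of $Y$ with its centre. We normalize the embedding so that $e_j$ and $f_j$ come from the upper and lower Gauss factors, and
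\[
\psi_j(u)=D_j(w)^{-1}D_{j+1}(w),\qquad w=-(u+\rho_j)/2.
\]
This differs from \cite{Tsy} by a rescaling of $u$ and by the automorphism that exchanges the $e$'s and $f$'s and changes $u$ to $-u$. The elements $e_j[1]$ and $f_j[1]$ generate a copy of $\fsl(2n|1)$.

We regard $Y$-modules as ungraded. A finite-dimensional one always has a compatible parity grading, constant on generalized weight spaces, and we choose one in order to form tensor products. The $q$-character is an injective ring homomorphism on the Grothendieck ring \cite{Lu}.

For a $\gl(2n|1)$-module $E$, the \emph{evaluation module} $E(z)$ is given by $t_{ab}(u)\mapsto\delta_{ab}+\epsilon_aE_{ab}/(u+z/2)$. Suppose that $E$ is simple, and that $\epsilon_aE_{aa}$ acts by $\ell_a$ on its highest weight vector. On this vector $D_a(u)$ acts as $t_{aa}(u)$, so the highest $\ell$-weight of $E(z)$ is
\begin{equation}\label{eq:ev}
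\psi_j(u)=\frac{u-z+\rho_j-2\ell_{j+1}}{u-z+\rho_j-2\ell_j}.
\end{equation}

The $t_{ab}$ with $a,b\ne n+1$ generate $Y(\gl_{2n})$. Its fixed subalgebra $Y_0=Y(\fsl_{2n})$ lies in $Y$. Formula \eqref{eq:ev} holds for $Y_0$ with $\rho_j=j$. Let $R$ be the Grothendieck ring of finite-dimensional $Y_0$-modules, which is an integral domain. For $0<l<2n$, let $W_{l,a}\in R$ be the class of the fundamental module with $\psi_l=(u-a+2)/(u-a)$, and put $W_{0,a}=W_{2n,a}=1$. By \eqref{eq:ev},
\begin{equation}\label{eq:wedge}
[(\Lambda^l\CC^{2n})(z)]=W_{l,z-l+2},\qquad [(\Lambda^l\CC^{2n})^*(z)]=W_{2n-l,z-2n+l}.
\end{equation}

Restriction to $Y_0$ defines a ring homomorphism $\res$ with values in $R$. Indeed, for $a,b\ne n+1$ the extra term $t_{a,n+1}\otimes t_{n+1,b}$ of the coproduct lowers by $1$ the generalized eigenvalue of $E_{n+1,n+1}$ on the first factor. It therefore vanishes on the associated graded module of the corresponding filtration.

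\subsection{Simple modules of $\gl(2n|1)$}\label{ss:gl}
For dominant $\lambda\in\ZZ^{2n}$ and $c\in\CC$, let $\mathsf K(\lambda|c)$ be the Kac module. As a $\gl_{2n}$-module it is the tensor product of the irreducible module of highest weight $\lambda$ with $\Lambda^\bullet(\CC^{2n})^*$. By the Pieri rule,
\begin{equation}\label{eq:typ}
\varpi(\mathsf K(\lambda|c))=\Sigma^2s_\lambda=T_{\lambda,2n}+T_{\lambda-(0,\dots,0,1),2n}.
\end{equation}
Every finite-dimensional simple $\fsl(2n|1)$-module is the simple quotient of a Kac module, and $\mathsf K(\lambda|c)$ is simple unless $c+\lambda_k+2n-k=0$ for some $k$ \cite{Kac}. In that case $k$ is unique, and the character formula of Bernstein and Leites \cite{BL,VHKT} says that the value of $\varpi$ on the simple quotient is $T_{\lambda,k}$.

\section{Local description}\label{sec:local}
In this section we replace a module by the expansions of its currents at their poles.

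\subsection{Redundant relations}
\begin{lemma}\label{lem:auto}
Operators on a finite-dimensional space $V$ that satisfy \textup{(R1)--(R3)} also satisfy \textup{(R4)}.
\end{lemma}

\begin{proof}
We treat the $e$'s, the argument for the $f$'s being symmetric. Let $\mathcal F$ be the tensor algebra on the span of the symbols $e_i[\varphi]$, graded by the root lattice, and let $\mathcal K$ be the kernel of $\mathcal F\to A$. Suppose that some homogeneous $X\in\mathcal K$ acts nontrivially on $V$. Choose one whose degree $\beta=\sum m_i\alpha_i\ne0$ has minimal height.

By (R1)--(R3), the supercommutator of $f_i[1]$ with $X$ can be written as $\sum_kH_kX_k$, with linearly independent $H_k\in A^0$ and with $X_k\in\mathcal F$ of degree $\beta-\alpha_i$. This identity holds both on $V$ and in $A$. By the triangular decomposition, $X_k\in\mathcal K$, so $X_k$ acts by zero. Hence the nonzero operator $X$ supercommutes with every $f_i[1]$.

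If $A=U$, then $X$ is a lowest weight vector of $\End V$ for each subalgebra $U_{q_i}(\fsl_2)$. So $\beta$ is antidominant, which is impossible for a nonzero sum of simple roots.

If $A=Y$, put $e_j=e_j[1]$, $f_j=\frac12f_j[1]$ and $h_j=[e_j,f_j]$, where brackets are supercommutators. Then $[h_j,e_k]=b_{jk}e_k$ and $[h_j,f_k]=-b_{jk}f_k$. These relations and (R3) give an $\fsl_2$-triple $(e_j,h_j,f_j)$ for each $j\ne n,n+1$, and one more triple
\begin{equation}\label{eq:triple}
\big([e_n,e_{n+1}],\ h_n+h_{n+1},\ -[f_n,f_{n+1}]\big).
\end{equation}
The operator $X$ is a lowest weight vector of $\End V$ for all of them. Its weights are the successive differences $c_k-c_{k+1}$ of the sequence
\[
c=(m_1,\ m_2-m_1,\ \dots,\ m_n-m_{n-1},\ m_{n+2}-m_{n+1},\ \dots,\ m_{2n}-m_{2n-1},\ -m_{2n}).
\]
So $c$ is weakly increasing. It begins with $m_1\ge0$ and ends with $-m_{2n}\le0$, hence $c=0$. This gives $\beta=0$, a contradiction.
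\end{proof}

\subsection{The common set of vertices}
Define
\[
\VV=\{(j,a)\mid 1\le j\le2n,\ a\in n-j+2\ZZ\}.
\]
A vertex $v=(j,a)$ has \emph{position} $a_v=a$. It lies \emph{over} the node $j$ of $Y$, and over the node $\bar\jmath=\min(j,2n+1-j)$ of $U$. Since $j$ and $2n+1-j$ have opposite parity, each integer is the position of exactly one vertex over each node of $U$.

We call an $\ell$-weight of $A$ \emph{balanced} if it has the form
\begin{equation}\label{eq:bal}
\psi_i(u)=\prod_{v\text{ over }i}\sh(u-a_v)^{m_v},\qquad\text{with }\sum_am_{(j,a)}=0\text{ for every }j,
\end{equation}
where the $m_v$ are integers, almost all zero. For $U$ these are exactly the monomials of degree $0$ in the $y_{i,a}$. Thus $\cC^0$ and $\cS$ are the categories of finite-dimensional modules with balanced $\ell$-weights, for $U$ and $Y$ respectively.

For $v$ over $i$ and $w$ over $k$, put $\sigma_{vw}=\sigma_{ik}$ and $g_{vw}(\xi,\eta)=g_{ik}(a_v+\xi,a_w+\eta)$. Then $g_{vw}(\xi,\eta)g_{wv}(\eta,\xi)=1$. Moreover $g_{vw}$ is $(\xi-\eta)^{C_{vw}}$ times a unit of $\CC[[\xi,\eta]]$, where
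\[
C_{vw}=\delta_{a_v-a_w,-b_{ik}}-\delta_{a_v-a_w,b_{ik}}.
\]

\begin{lemma}\label{lem:quiver}
\textup{(a)} The matrix $C$ is the same for $U$ and for $Y$.

\textup{(b)} For both algebras, $\sigma_{vv}g_{vv}(0,0)=-1$.

\textup{(c)} $C$ is injective on the space $\CC^{(\VV)}$ of finitely supported vectors.
\end{lemma}

\begin{proof}
(a) Let $v=(j,a)$ and $w=(k,c)$, and suppose that $C_{vw}\ne0$ for $U$. Then $b=b_{\bar\jmath\bar k}$ is nonzero and $j-k\equiv a-c\equiv b\pmod2$. There are three cases.
\begin{itemize}
\item If $\bar\jmath=\bar k<n$, then $b=2$ and $j=k$.
\item If $\bar\jmath=\bar k=n$, then $b=1$ and $\{j,k\}=\{n,n+1\}$.
\item If $|\bar\jmath-\bar k|=1$, then $b=-1$ and $|j-k|=1$.
\end{itemize}
These are exactly the pairs $(j,k)$ for which the entry $b_{jk}$ of $Y$ is nonzero, and in each case that entry equals $b$.

(b) If $v$ lies over an odd node, then $g_{vv}=1$ and $\sigma_{vv}=-1$. Otherwise $b_{ii}\ne0$, so $g_{vv}(0,0)=-1$ and $\sigma_{vv}=1$.

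(c) Using the nodes of $U$, identify $\CC^{(\VV)}$ with $\CC[t^{\pm1}]^n$. Then $C$ is the matrix $(t^{-b_{ik}}-t^{b_{ik}})$. After division by $t^{-1}-t$, its value at $t=1$ is the positive definite matrix $(b_{ik})$.
\end{proof}

\subsection{Local data}
Let $\mathcal D_\xi=\CC((\xi))/\CC[[\xi]]$, a module over $\CC[[\xi]]$. For an operator-valued Laurent series $\psi$, put
\[
\Delta(\psi)=\sum_{r,s\ge0}\Res_{\zeta=0}\big(\zeta^{r+s}\psi(\zeta)\,d\zeta\big)\,\xi^{-r-1}\eta^{-s-1}\in\End V\otimes\mathcal D_\xi\otimes\mathcal D_\eta .
\]
For every operator-valued power series $H(\xi,\eta)$ we have
\begin{equation}\label{eq:Delta}
\Delta(\psi)\,H(\xi,\eta)=\Delta\big(\psi(\zeta)H(\zeta,\zeta)\big).
\end{equation}

\begin{definition}
A \emph{local datum} for $A$ on a finite-dimensional space $V$ consists of operators $p_{v,r}$ and elements $e_v(\xi),f_v(\xi)\in\End V\otimes\mathcal D_\xi$, for $v\in\VV$ and $r\ge0$, almost all zero, with the following properties.
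\begin{itemize}
\item[(L1)] The $p_{v,r}$ commute. The $p_{v,0}$ are diagonalizable with integer eigenvalues, and $\sum_ap_{(j,a),0}=0$ for every $j$. The $p_{v,r}$ with $r>0$ are nilpotent.
\item[(L2)] $[p_{v,r},e_w(\eta)]=C_{vw}\eta^re_w(\eta)$ and $[p_{v,r},f_w(\eta)]=-C_{vw}\eta^rf_w(\eta)$.
\item[(L3)] $e_v(\xi)f_w(\eta)-\sigma_{vw}f_w(\eta)e_v(\xi)=\delta_{vw}\Delta(\psi_v)$.
\end{itemize}
Here $\psi_v(\xi)$ is the Laurent expansion of $\psi_i(a_v+\xi)$ for $v$ over $i$, and
\begin{equation}\label{eq:psi}
\psi_i(u)=\prod_{v\text{ over }i}\sh(u-a_v)^{p_{v,0}}\exp\Big(\sum_{r\ge1}\frac{p_{v,r}}{r!}(-\partial_u)^r\log\sh(u-a_v)\Big).
\end{equation}
\end{definition}

By Lemma~\ref{lem:quiver}(a), only (L3) depends on $A$. By (L1), the function \eqref{eq:psi} is rational on the curve, is regular and invertible at infinity, and satisfies the normalization in (R1). The polar part of $\psi_v'\psi_v^{-1}$ is $\sum_rp_{v,r}\xi^{-r-1}$.

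By (L2), moving $e_w(\eta)$ to the left of \eqref{eq:psi} replaces $p_{v,r}$ by $p_{v,r}+C_{vw}\eta^r$. By Taylor's formula, this multiplies \eqref{eq:psi} by $\prod_{v\text{ over }i}\sh(u-a_v-\eta)^{C_{vw}}$. Thus (L1) and (L2) imply, for $w$ over $k$,
\begin{equation}\label{eq:conj}
\psi_i(u)e_w(\eta)=g_{ik}(u,a_w+\eta)\,e_w(\eta)\psi_i(u),
\end{equation}
and the same relation for $f_w$ with $g_{ik}^{-1}$.

\begin{proposition}\label{prop:local}
An $A$-module structure on $V$ with balanced $\ell$-weights is the same thing as a local datum for $A$. Module maps are the linear maps that commute with the local data. The $\ell$-weight spaces are the joint eigenspaces of the $p_{v,0}$, and the eigenvalues are the exponents $m_v$ in \eqref{eq:bal}.
\end{proposition}

\begin{proof}
Given a local datum, define $\psi_i$ by \eqref{eq:psi} and put
\begin{equation}\label{eq:glob}
e_i[\varphi]=\sum_{v\text{ over }i}\Res_{\xi=0}\varphi(a_v+\xi)e_v(\xi)\,d\xi,
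\end{equation}
and similarly for $f_i$. Then (R1) holds, (R2) follows from \eqref{eq:conj}, and (R3) follows from (L3) and the residue theorem. By Lemma~\ref{lem:auto}, we obtain a module. For $A=U$ it is of type $1$, because the eigenvalues of $K_i$ are powers of $q$.

Conversely, let $V$ be a module with balanced $\ell$-weights. Fix a node $k$, and choose $i$ with $b_{ik}\ne0$. By (R2), commutators with suitable coefficients of $\log\psi_i$ send $e_k[\varphi]$ to $e_k[u\varphi]$ for $Y$, and to $e_k[q^{\pm2u}\varphi]$ for $U$. Here we divide $\psi_i$ by its constant term before taking the logarithm. So the kernel of $\varphi\mapsto e_k[\varphi]$ is an ideal of finite codimension in $\mathcal O$. Hence $e_k$ is a sum of components supported at finitely many points of the curve, and so is $f_k$. By (R3), the series $\psi_k$ are expansions of one rational function, whose poles lie in the support of $e_k$.

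If $e_k$ or $f_k$ has a nonzero component at a point $c$, then by (R2) the $i$-th components of two $\ell$-weights have quotient $g_{ik}(u,c)$. Both $\ell$-weights are balanced, so $c$ is the position of a vertex over $k$. Therefore $e_k$ and $f_k$ have unique expressions of the form \eqref{eq:glob}.

Define $p_{v,r}=\Res_{\xi=0}\xi^r\psi_v'(\xi)\psi_v(\xi)^{-1}d\xi$. On an $\ell$-weight space, $\psi_i$ is the product of the scalar function \eqref{eq:bal} and a unipotent rational function. This gives (L1), with $p_{v,0}=m_v$ on that space. The quotient of the two sides of \eqref{eq:psi} is unipotent, and its logarithm has no pole on the completed curve. So it is constant, and it equals $1$ by the normalization in (R1). Taking the logarithmic derivative in (R2) and then residues gives (L2). Finally, (R3) gives (L3), since functions in $\mathcal O$ have arbitrary jets at finitely many points. The two constructions are mutually inverse, and the remaining assertions follow.
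\end{proof}

\section{From type $B_n^{(1)}$ to $\fsl(2n|1)$}\label{sec:functor}
We now transform local data for $U$ into local data for $Y$, and then locate the evaluation modules.

\subsection{The isomorphism of categories}
\begin{theorem}\label{thm:A}
There is an isomorphism of categories $\bF:\cC^0\to\cS$ which is the identity on underlying vector spaces and on morphisms. It preserves $\ell$-weight spaces, highest weight vectors and the exponents $m_v$ of \eqref{eq:bal}. It induces a ring isomorphism $K(\cC^0)\cong K(\cS)$, and $\chi(V)=\varpi(\bF V)$ for all $V\in\cC^0$.
\end{theorem}

\begin{proof}
In this proof $g$ and $\psi$ refer to $U$, while $\tilde g$, $\tilde\psi$ and $\sigma$ refer to $Y$.

\emph{Step 1: two choices, independent of the module.}
By Lemma~\ref{lem:quiver}(a),(b), the series $\gamma_{vw}=\sigma_{vw}\tilde g_{vw}/g_{vw}$ is a unit of $\CC[[\xi,\eta]]$, and
\[
\gamma_{vw}(\xi,\eta)\gamma_{wv}(\eta,\xi)=1,\qquad\gamma_{vv}(0,0)=1 .
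\]
We can therefore choose logarithms $\lambda_{vw}$ of $\gamma_{vw}$ with $\lambda_{wv}(\eta,\xi)=-\lambda_{vw}(\xi,\eta)$. For $v=w$ we take the logarithm without constant term. Write $\lambda_{vw}=\sum_r\lambda_{vw,r}(\xi)\eta^r$ and put $c_{vw}=\exp(\lambda_{vw}/2)$. Then
\begin{equation}\label{eq:c}
c_{vw}^2=\gamma_{vw},\qquad c_{wv}(\eta,\xi)=c_{vw}(\xi,\eta)^{-1},\qquad c_{vv}(\xi,\xi)=1 .
\end{equation}
By Lemma~\ref{lem:quiver}(c), we can also choose a linear map $G:\CC^{(\VV)}\to\CC^{(\VV)}$ with $GC=1$.

\emph{Step 2: Cartan series.}
Let $(p,e,f)$ satisfy (L1) and (L2). Put $\nu_{w,r}=\sum_vG_{wv}p_{v,r}$. Almost all of these operators vanish, and $[\nu_{w,r},e_{w'}(\eta)]=\delta_{ww'}\eta^re_w(\eta)$, with the opposite sign for $f$. Define
\[
\Phi_v(\xi)=\exp\Big(\frac12\sum_{w,r}\lambda_{vw,r}(\xi)\,\nu_{w,r}\Big),\qquad
\Psi_v(\xi)=\tilde\psi_v(\xi)\,\psi_v(\xi)^{-1}\,\Phi_v(\xi)^{-1},
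\]
where $\psi_v$ and $\tilde\psi_v$ are formed from the same operators $p$ by \eqref{eq:psi}. The factors of \eqref{eq:psi} indexed by vertices other than $v$ are invertible power series in $\xi$, and so is $(q^\xi-q^{-\xi})/\xi$. Hence $\Phi_v$ and $\Psi_v$ are invertible power series with coefficients in the commutative algebra generated by the $p$'s. By the definition of $\Phi_v$, and by \eqref{eq:conj} for both algebras,
\begin{equation}\label{eq:PhiPsi}
\begin{aligned}
\Phi_v(\xi)f_w(\eta)&=c_{vw}(\xi,\eta)^{-1}f_w(\eta)\Phi_v(\xi),\\
\Psi_w(\eta)e_v(\xi)&=\sigma_{vw}\,c_{wv}(\eta,\xi)\,e_v(\xi)\Psi_w(\eta).
\end{aligned}
\end{equation}
For the second line we used $\tilde g_{wv}/(g_{wv}c_{wv})=\sigma_{vw}c_{wv}$.

\emph{Step 3: the new currents.}
Put
\[
\tilde e_v(\xi)=e_v(\xi)\Phi_v(\xi),\qquad \tilde f_v(\xi)=f_v(\xi)\Psi_v(\xi).
\]
They satisfy (L2). By \eqref{eq:c} and \eqref{eq:PhiPsi},
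\[
\tilde e_v(\xi)\tilde f_w(\eta)-\sigma_{vw}\tilde f_w(\eta)\tilde e_v(\xi)
=\big(e_v(\xi)f_w(\eta)-f_w(\eta)e_v(\xi)\big)\,c_{vw}(\xi,\eta)^{-1}\Phi_v(\xi)\Psi_w(\eta).
\]
By \eqref{eq:Delta} and \eqref{eq:c}, right multiplication by the invertible series $c_{vv}^{-1}\Phi_v\Psi_v$ takes $\Delta(\psi_v)$ to $\Delta(\tilde\psi_v)$. So $(p,e,f)$ satisfies (L3) for $U$ if and only if $(p,\tilde e,\tilde f)$ satisfies (L3) for $Y$. The series $\Phi_v$ and $\Psi_v$ are given by universal formulas in the $p$'s. Hence the construction is bijective and compatible with morphisms, and Proposition~\ref{prop:local} gives $\bF$.

\emph{Step 4: characters.}
The functor preserves the $\ell$-weight spaces and their exponents, so it identifies $q$-characters. These are injective ring homomorphisms on both sides, which gives the ring isomorphism.

On the $\ell$-weight space with exponents $m_v$, the element $K_i$ acts by $q^{-\sum a_vm_v}$, summed over the vertices over the node $i$ of $U$. The generalized eigenvalue of $2h_j$ is $-\sum a_vm_v$, summed over the vertices over the node $j$ of $Y$. So $K_i$ has eigenvalue $q^{2(h_i+h_{2n+1-i})}$. A vector of $\fsl_{2n}$-weight $(\Lambda_1,\dots,\Lambda_{2n})$ therefore has $\so_{2n+1}$-weight $(\Lambda_i-\Lambda_{2n+1-i})_{1\le i\le n}$. This is the equality $\chi(V)=\varpi(\bF V)$.
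\end{proof}

\subsection{Evaluation modules}
\begin{proposition}\label{prop:ev}
Let $z\in n+2\ZZ$.

\textup{(a)} If $E$ is a finite-dimensional simple $\gl(2n|1)$-module with integral weights, then $E(z)\cong\bF(L(m))$ for a dominant monomial $m$ of degree $0$.

\textup{(b)} Let $i<n$. Then
\[
(\Lambda^i\CC^{2n|1})(z)\cong\bF(V_{i,z-i+2}),\qquad(\Lambda^i\CC^{2n|1})^*(z)\cong\bF(V_{i,z-2n+1+i}).
\]

\textup{(c)} For each dominant $\lambda\in\ZZ^{2n}$ there is a dominant monomial $m_\lambda$ such that
\[
\mathsf K(\lambda|c)(z)\cong\bF\big(L(m_\lambda)\otimes S_{z-3n+1-2c}\big)
\]
for all but finitely many $c\in\ZZ$. We have $m_0=y_{n,z-n}$ and $\chi(L(m_\lambda))=\Sigma s_\lambda$.
\end{proposition}

\begin{proof}
(a) The $\ell$-weight \eqref{eq:ev} is balanced. Let $m$ be the monomial with the same exponents $m_v$. It suffices to show that $m$ is dominant, since then $\bF(L(m))$ and $E(z)$ are simple with the same highest $\ell$-weight.

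A node $j\ne n,n+1$ contributes the product of the $y_{\bar\jmath,z-\rho_j+2t}$ for $\ell_{j+1}<t\le\ell_j$. We have $\rho_n=n$ and $\rho_{n+1}=n-1$. So if $\ell_n>\ell_{n+2}$, the two odd nodes together contribute
\begin{equation}\label{eq:middle}
y_{n,\,z-n+1+2\ell_{n+1}}\ \prod_{2\ell_{n+2}+2\le t\le2\ell_n}y_{n,\,z-n+t}.
\end{equation}
Let $v$ be the highest weight vector. It is singular for the triple \eqref{eq:triple}, so $\ell_n\ge\ell_{n+2}$. If $\ell_{n+1}\ne\ell_{n+2}$, then $f_{n+1}v$ is a nonzero singular vector for that triple, of weight $\ell_n-\ell_{n+2}-1$, so $\ell_n>\ell_{n+2}$. The only remaining case is therefore $\ell_n=\ell_{n+1}=\ell_{n+2}$, where the odd nodes contribute $1$.

(b) Both modules are simple. Their highest weights are $\ell=(1^i,0^{2n+1-i})$ and $\ell=(0^{2n+1-i},(-1)^i)$. Apply the computation in (a).

(c) For almost all $c$ the Kac module is simple. Its highest weight for our ordering is obtained from $(\lambda|c)$ by subtracting the $n$ odd roots that involve the last $n$ even basis vectors. Thus
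\[
\ell=(\lambda_1,\dots,\lambda_n,\,-c-n,\,\lambda_{n+1}-1,\dots,\lambda_{2n}-1).
\]
By \eqref{eq:middle}, $m=m_\lambda\,y_{n,z-3n+1-2c}$, where $m_\lambda$ is dominant and independent of $c$, and $m_0=y_{n,z-n}$. The isomorphism now follows from (U4). Taking characters and using \eqref{eq:typ}, we get $\chi(L(m_\lambda))\Sigma=\Sigma^2s_\lambda$.
\end{proof}

\section{Langlands branching rule}\label{sec:branching}
This section computes restriction to $Y_0$ and extends it to modules of any degree. By (U1), there is a unique ring homomorphism $\cB:K(\cC)\to R$ with
\begin{equation}\label{eq:B}
\cB[V_{i,a}]=
\begin{cases}
\sum_{l=0}^{i}W_{l,\,a+i-l}, & i<n,\ a\equiv n-i\pmod2,\\[2pt]
\sum_{l=0}^{i}W_{2n-l,\,a-1-i+l}, & i<n,\ a\not\equiv n-i\pmod2,\\[2pt]
\sum_{l=0}^{2n}W_{l,\,a+n-l}, & i=n,\ a\text{ even},\\[2pt]
1, & i=n,\ a\text{ odd}.
\end{cases}
\end{equation}

\begin{theorem}\label{thm:B}
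Let $V\in\cC^\kappa$.

\textup{(a)} If $\kappa=0$, then $\cB[V]$ is the class of the restriction of $\bF V$ to $Y_0$.

\textup{(b)} For every $\kappa$, $\cB[V]$ is a nonnegative combination of classes of simple modules.

\textup{(c)} $\varpi(\cB[V])=\Sigma^\kappa\chi(V)$.
\end{theorem}

\begin{proof}
(a) The map $\cB_0=\res\circ\,\bF$ is a ring homomorphism on $K(\cC^0)$. This ring is generated by the $[V_{i,a}]$ with $i<n$ and by the products $[S_a][S_b]$ with $a$ even and $b$ odd.

As a $\gl_{2n}$-module, $\Lambda^i\CC^{2n|1}=\bigoplus_{l\le i}\Lambda^l\CC^{2n}$. The restriction of an evaluation module is an evaluation module at the same point. So Proposition~\ref{prop:ev}(b) and \eqref{eq:wedge} give $\cB_0[V_{i,a}]=\cB[V_{i,a}]$ for $i<n$.

Next, apply Proposition~\ref{prop:ev}(c) with $\lambda=0$ and $z=a+n$. The restriction of $\mathsf K(0|c)$ is $\Lambda^\bullet(\CC^{2n})^*$ for every $c$, so \eqref{eq:wedge} gives
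\[
\cB_0([S_a][S_b])=\cB[S_a]\qquad\text{if $|a-b|$ is large.}
\]
The bound is independent of $a$, since all the modules involved may be shifted by even integers. For arbitrary $a$ and $b$, choose an even $a'$ far from $b$, and then an odd $b'$ far from $a$ and $a'$. Applying $\cB_0$ to
\[
([S_a][S_b])([S_{a'}][S_{b'}])=([S_a][S_{b'}])([S_{a'}][S_b])
\]
gives $\cB_0([S_a][S_b])\,\cB[S_{a'}]=\cB[S_a]\,\cB[S_{a'}]$. Since $R$ is a domain, $\cB_0$ and $\cB$ agree on $[S_a][S_b]$.

(b) If $\kappa\ge0$, then $V\otimes S_1^{\otimes\kappa}\in\cC^0$ and $\cB[S_1]=1$, so the assertion follows from (a).

For $\kappa<0$ we use descending induction. Write $\cB[V]=\sum_Mc_M[M]$, a finite sum over simple modules. For even $a$ we have $V\otimes S_a\in\cC^{\kappa+1}$, so
\begin{equation}\label{eq:far}
\cB[V]\,\cB[S_a]=2\sum_Mc_M[M]+\sum_M\sum_{0<l<2n}c_M[M]\,W_{l,a+n-l}
\end{equation}
is a nonnegative combination of simple classes. For $0<l<2n$, every $\ell$-weight of $W_{l,a+n-l}$ is nontrivial, because its weight is nonzero. Its zeros and poles lie within a bounded distance of $a$. Hence, for large $a$, no $\ell$-weight of $[M]W_{l,a+n-l}$ is an $\ell$-weight of one of the finitely many $M'$ with $c_{M'}\ne0$. The coefficient of such an $[M']$ in \eqref{eq:far} is then $2c_{M'}$, so $c_{M'}\ge0$.

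(c) Both sides are multiplicative, so it suffices to consider fundamental modules. For $i<n$, use (a) and Theorem~\ref{thm:A}. For $S_a$, both sides equal $\Sigma^2$ if $a$ is even and $1$ if $a$ is odd.
\end{proof}

We now pass to the Langlands dual algebra. By \cite{GTL}, the simple $Y_0$-modules whose $\ell$-weights have integer zeros and poles correspond to simple modules of type $A_{2n-1}^{(1)}$, compatibly with $q$-characters. The folding homomorphism of \cite{H10} sends these to simple modules of type $A_{2n-1}^{(2)}$ \cite{KKKO,NW}, and it acts on ordinary characters by $\varpi$. Composing with $\cB$, we obtain a ring homomorphism from $K(\cC)$ to the Grothendieck ring of the Langlands dual algebra which sends modules to modules.

\begin{corollary}\label{cor:FH}
Let $V$ be a simple finite-dimensional $U$-module with integer weights. Then $\Pi(\chi(V))$ is the character of a module of type $A_{2n-1}^{(2)}$. It dominates the character of a simple module with the same highest weight.
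\end{corollary}

\begin{proof}
Shifting all spectral parameters by one step exchanges $\cC^\kappa$ and $\cC^{-\kappa}$ and preserves $\chi$. So Theorem~\ref{thm:B}(b),(c) gives
\begin{equation}\label{eq:div}
\chi(V')\in\Sigma^{|\kappa|}\sum_\lambda\NN s_\lambda\qquad\text{for all }V'\in\cC^\kappa .
\end{equation}
By (U3), $\chi(V)$ lies in $\Sigma^N\sum_\lambda\NN s_\lambda$ for some $N\ge0$, and $N$ is even because the weights are integers. By \eqref{eq:typ}, $\chi(V)$ is a sum of $s_\lambda$'s. Each of them is the character of a simple module of the twisted algebra, obtained by folding an evaluation module. A summand that contains the highest weight of $V$ has it as its own highest weight.
\end{proof}

\section{The extension problem}\label{sec:extension}
We can now describe the set of all characters of finite-dimensional $U$-modules.

\begin{theorem}\label{thm:C}
A finite-dimensional $U_q(\so_{2n+1})$-module $M$ of type $1$ is the restriction of a $U$-module if and only if
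\[
\chi(M)\in\sum_{\lambda,k}\NN\,T_{\lambda,k}+\sum_\lambda\NN\,\Sigma s_\lambda ,
\]
where $\lambda\in\ZZ^{2n}$ is dominant and $1\le k\le2n$.
\end{theorem}

\begin{proof}
Let $\mathcal N_0$ and $\mathcal N_1$ be the two sums on the right, and put $\mathcal N=\mathcal N_0+\mathcal N_1$. By Section~\ref{ss:gl}, $\mathcal N_0$ is the set of values of $\varpi$ on finite-dimensional $\fsl(2n|1)$-modules. It is therefore closed under products. It is contained in $\sum\NN s_\lambda$, and it contains every $\Sigma^2s_\lambda$ by \eqref{eq:typ}. It follows that $\mathcal N$ is closed under products, and that it contains $\Sigma^Ns_\lambda$ for all $N\ge1$.

Suppose that $M$ is the restriction of a $U$-module. By taking composition factors and using (U3), we may assume that this module is a simple object $V$ of some $\cC^\kappa$. If $\kappa=0$, then $\chi(V)=\varpi(\bF V)\in\mathcal N_0$ by Theorem~\ref{thm:A}. If $\kappa\ne0$, then $\chi(V)\in\mathcal N$ by \eqref{eq:div}.

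Conversely, let $E$ be the simple quotient of $\mathsf K(\lambda|c)$ with $c=k-2n-\lambda_k$. By Proposition~\ref{prop:ev}(a), there is a $U$-module with character $\varpi(E)=T_{\lambda,k}$. By Proposition~\ref{prop:ev}(c), there is one with character $\Sigma s_\lambda$. So every element of $\mathcal N$ is the character of a direct sum of $U$-modules. A finite-dimensional $U_q(\so_{2n+1})$-module of type $1$ is determined by its character, and the theorem follows.
\end{proof}

The criterion can be checked by a finite search, since only finitely many of the generators have dimension at most $\dim M$. By \cite{GTL}, it also decides which $\so_{2n+1}$-modules extend to the Yangian. We end with two examples.

\begin{example}
For $0\le i<2n$ we have $T_{0,2n-i}=\sum_{l=0}^is_{(1^l,0^{2n-l})}$. For $0<i<n$ this is the character of the $i$-th fundamental module. After folding and a common spectral shift, the second line of \eqref{eq:B} is the branching rule of \cite{GLW} for this module.

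The adjoint representation has character $s_{(1,1,0,\dots,0)}+s_{(1,0,\dots,0)}$. This is a character of the Langlands dual algebra, although the adjoint representation does not extend. So the condition of Theorem~\ref{thm:C} is strictly stronger than that of Corollary~\ref{cor:FH}.
\end{example}

\begin{example}
Let $\mu_1\ge\dots\ge\mu_n\ge0$ be integers, and let $E$ be the simple $\gl(2n|1)$-module with $\ell=(\mu_1,\dots,\mu_n,0,\dots,0)$. The proof of Proposition~\ref{prop:ev} gives $E(z)\cong\bF(L(m))$, where
\[
m=\prod_{i<n}\ \prod_{\mu_{i+1}<t\le\mu_i}y_{i,\,z-i+2t}\ \prod_{0<t\le2\mu_n}y_{n,\,z-n+t}.
\]
This is the highest monomial of a minimal affinization of highest weight $\mu$ \cite{CP}. So that module is irreducible under the Lie superalgebra $\fsl(2n|1)$. Its character is $T_{(\mu,0^n),2n}$, the sum of the $s_\nu$ over the partitions $\nu$ obtained from $\mu$ by removing a vertical strip. This is the decomposition found in \cite{GLW} for minimal affinizations, and it is the branching rule from $\gl(2n|1)$ to $\gl_{2n}$.
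\end{example}

\end{document}
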